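\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,xspace,hyperref}
\newcommand{\mso}{\textsc{mso}\xspace}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Mm}{\mathcal M}
\newcommand{\Pp}{\mathcal P}
\newcommand{\hole}{\square}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Bounded \mso width implies definable tree decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Boja\'nczyk's conjecture that every class of finite structures of bounded \mso width has definable tree decompositions. The structures may have relations of any arity, whose arguments may be sets. It follows that recognisability equals definability in counting \mso for hypergraphs of bounded width, and for matroids of bounded branchwidth over a finite field.
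\end{abstract}

\section{Introduction}

This paper concerns the problem of parsing a structure in monadic second-order logic (\mso). Suppose that a structure is assembled along some tree, with a bounded amount of information passing through each edge. Can such a tree be defined in the structure itself? A positive answer is the usual route from recognisability to definability, because a formula that has access to the tree can guess and verify the run of a tree automaton.

Boja\'nczyk~\cite{category} posed this question for all finite structures at once. He allows relations on sets as well as on elements, so that graphs, hypergraphs and matroids are covered. A class has \emph{bounded \mso width} if it is contained in the image of an \mso transduction from trees. It has \emph{definable tree decompositions} if some \mso transduction sends it to trees and a second one undoes the first. He showed that recognisability differs from definability when the first property fails, and agrees with it when the second property holds. He conjectured that the two properties are equivalent~\cite[Section 5]{category}.

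For graphs under incidence representation, the conjecture is the theorem of Boja\'nczyk and Pilipczuk on treewidth~\cite{treewidth}. For graphs under edge representation, the linear case is due to Boja\'nczyk, Grohe and Pilipczuk~\cite{linear}, and rankwidth two to Kalampakas~\cite{kalampakas}. The general case for graphs was recently proved by Siebertz~\cite{siebertz}, whose result is the closest to ours. Beyond graphs, the known cases include laminar hypergraphs~\cite{category,treelike,laminar} and matroids of bounded pathwidth over a finite field~\cite{pathwidth}. As far as we know, the conjecture was open for ternary relations, for hypergraphs, and for representable matroids of bounded branchwidth given by their independent sets. The proof of Siebertz uses tangles, and hence submodularity of cut-rank, for which we know no counterpart in general structures.

We prove the whole conjecture, in a slightly stronger form.
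\begin{description}
\item[Definable tree decompositions (Theorem~\ref{thm:main}).] Every structure of bounded width carries a tree on the same universe such that, after colouring, each of the two is definable in the other.
\item[Recognisability (Corollary~\ref{cor:reco}).] In a definable class of structures, recognisability equals definability if and only if the class has bounded \mso width.
\item[Rank-decreasing transductions (Corollary~\ref{cor:rank}).] On inputs of bounded width, a transformation is contained in an \mso transduction if and only if it keeps sets of small rank small. Boja\'nczyk and Ohlmann proved this for bounded treewidth and conjectured the extension~\cite{rank}.
\end{description}
As in~\cite{category}, the logic has modulo counting. We use counting to find the tree, which~\cite{treewidth,linear,siebertz} avoid for graphs, so that aspect of their results is not recovered here.

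The proof does not rely on the earlier cases. It first shows, without worrying about definability, that there is a \emph{tight} tree: one that has the same sets of bounded rank as the structure. This step uses Colcombet's factorisation theorem~\cite{colcombet}, much as~\cite{treewidth,linear} use Simon's. Next, it shows that a tight tree is always definable, by using parities to certify that a set cuts the tree in as many places as it possibly can. Finally, it recovers the structure from the tree. The first step is the longest, and it is given in Appendix~\ref{ap:tight}.

\section{Rank}

We follow the terminology of~\cite{category}. Structures are finite, and each argument of a relation is either an element or a set. We use the standard facts about \mso on trees and about transductions~\cite{book} without further comment.

Fix a finite vocabulary whose relations have at most $m$ arguments. A \emph{configuration} on a set $X$ is a function $X\to\{0,1\}^m$, that is, a tuple of $m$ subsets of $X$. Identify elements with singletons. A structure with universe $V$ is then described by the function $F$ that maps a configuration on $V$ to the set of relation names that it satisfies, ignoring surplus arguments. The following definition applies to any function $F$ on configurations.

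\begin{definition}[Rank]
Configurations $a,a'$ on $X\subseteq V$ are \emph{$X$-equivalent} if $F(ab)=F(a'b)$ for every configuration $b$ on $V\setminus X$. The \emph{rank} of $X$ is the number of equivalence classes.
\end{definition}

For hypergraphs this is the sensitivity from~\cite[Appendix A]{category}. For every $r$, having rank at most $r$ is expressible in \mso.

A set $X$ \emph{splits} a set $P$ if $P$ meets both $X$ and its complement; otherwise $X$ is \emph{constant} on $P$. It \emph{separates} two elements if it contains exactly one of them. A quantity is \emph{bounded} if it has an upper bound that depends only on the vocabulary and on the formulas and bounds in the hypotheses. For example, ``sets of bounded rank split boundedly many parts'' means that the number of split parts is at most a fixed function of the rank.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item A Boolean combination of boundedly many sets of bounded rank has bounded rank.
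\item A set of bounded rank also has bounded rank with respect to the truth value of a fixed \mso formula, viewed as a function of its free variables.
\item If a partition is defined by a fixed formula with set parameters, then sets of bounded rank split boundedly many of its parts.
\end{enumerate}
\end{lemma}
\begin{proof}
For complements, a matrix with boundedly many distinct rows and entries has boundedly many distinct columns. For $X\cap Y$, choose a representative $c_j$ of each class of configurations on $V\setminus X$. The class of a configuration $a$ on $X\cap Y$ is determined by the $Y$-classes obtained by extending $a$ with the restrictions of the $c_j$ to $Y\setminus X$.

The second item is the usual induction on formulas. It is clear for atomic formulas, conjunction at most multiplies the numbers of classes, and a quantifier at most exponentiates them.

For the third item, apply the second to the formula ``$Y$ is a part''. The intersections of $X$ with the parts that it splits are pairwise inequivalent.
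\end{proof}

\subparagraph*{Binary decompositions.}
A \emph{binary decomposition} is a rooted binary tree $T$ whose leaves are the elements of the structure. We write $T_t$ for the subtree at $t$ and $V_t$ for its set of leaves. The decomposition has \emph{width} at most $k$ if every $V_t$ has rank at most $k$. The width of a structure is the least width of a binary decomposition.

A class of bounded \mso width has bounded width in this sense; for hypergraphs see~\cite[Appendix A]{category}. Indeed, unranked trees can be interpreted in binary ones, colours can be stored in labels, and copies of a node can be attached as leaves. Hence the structures in the class are defined by fixed formulas on some of the leaves of labelled binary trees. The states of the automata for these formulas bound the ranks of the sets $V_t$.

Conversely, in a decomposition of width $k$, number the $V_t$-classes and call them the \emph{states} at $t$. Label each leaf by the map from its configurations to its states. Label each inner node by the table that computes its state from the states of its children. Together with the values of $F$ at the root, these labels compute $F$. Therefore every \mso formula about the structure translates into one about the labelled tree $T$.

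\section{Definable tree decompositions}

This section states the main theorem and reduces it to three propositions.

\begin{theorem}\label{thm:main}
For every vocabulary and every $k$, there are a finite set of colours and \mso formulas with the following property. Every structure of width at most $k$ admits a colouring, and a rooted tree whose nodes are its elements, such that the formulas define the parent relation in the coloured structure, and define the relations of the structure in the coloured tree.
\end{theorem}

\begin{corollary}\label{cor:conjecture}
A class of structures has bounded \mso width if and only if it has definable tree decompositions.
\end{corollary}
\begin{proof}
A decoding witnesses bounded \mso width. Conversely, let the encoding guess a colouring, check that the first formula defines a tree from which the other formulas recover the input, and output this coloured tree. The decoding applies the other formulas. Coloured trees can be encoded in uncoloured ones~\cite[Section 4]{category}.
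\end{proof}

As in the definition of bounded \mso width in~\cite{category}, the trees here range over a subclass of trees. This is unavoidable, since there are uncountably many classes of paths and only countably many decodings. If the class of structures is definable, then we can filter the outputs of the decoding, and so use the class of all trees.

The tree in Theorem~\ref{thm:main} will be of the following kind.

\begin{definition}[Tight tree]\label{def:tight}
Let $\Gamma$ be a tree whose nodes are the elements of a structure. A \emph{side} is a union of components of $\Gamma-x$, for a single node $x$. The \emph{norm} of a set $X$ is the least size of a set $R$ of nodes such that $X$ is constant on each component of $\Gamma-R$. The tree is \emph{tight} if its sides have bounded rank, and sets of bounded rank have bounded norm.
\end{definition}

\begin{example}\label{ex:path}
A path is a tight tree for itself. It also has a balanced binary decomposition into intervals. This decomposition has bounded width, but a prefix of the path can split logarithmically many of its intervals. Thus a tight tree may look very different from the decomposition that we are given.
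\end{example}

\begin{proposition}\label{prop:tight}
Every structure of bounded width has a tight tree.
\end{proposition}

\begin{proposition}\label{prop:partition}
Consider a structure of width at most $k$, and a partition $\Pp$ of its universe such that every set of rank at most $k$ splits at most $n$ parts. Then $\Pp$ is defined by a formula with set parameters, where the formula depends only on $k$, $n$ and the vocabulary.
\end{proposition}

\begin{proposition}\label{prop:decode}
Let $\Gamma$ be a rooted tree on the universe of a structure, whose sides have bounded rank. Then the relations of the structure are defined by fixed formulas in a colouring of $\Gamma$ with boundedly many colours.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take a tight tree and choose a root. A \emph{star} is a node together with its children. The stars of the nodes at even depth, completed with singletons, form a partition. The same holds for odd depth. A set of norm $n$ splits at most $n$ parts in each partition, so both are definable by Proposition~\ref{prop:partition}. Together with the parity of the depth, they define the parent relation. Proposition~\ref{prop:decode} gives the formulas in the other direction.
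\end{proof}

\section{Definable partitions}

In this section we prove Proposition~\ref{prop:partition}. Call a set \emph{simple} if it has rank at most $k$, and assume $n\ge1$. Choose a \emph{centre} in each part.

Fix a binary decomposition $T$ of width $k$. Each part spans a subtree of $T$. Since the sets $V_t$ are simple, each node lies in boundedly many of these subtrees. Any family of subtrees with this property can be coloured greedily, from the root down, so that subtrees sharing a node get different colours and boundedly many colours are used. By marking the edges of each colour, we may assume that $\Pp$ is definable on $T$. Our task is to define it without access to $T$.

\subparagraph*{Parities.}
Counting is used to identify chosen sets in~\cite{category,treelike}. We need a general form of this idea. Its proof is the familiar bound on the critical exponent of a binary matroid in terms of small cocircuits.

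\begin{lemma}\label{lem:hash}
Suppose that a fixed formula assigns a set of nodes $B_t$ to each node $t$ of a labelled binary tree. There is a map $h$ from nodes to $\mathbb F_2^d$, with $d$ bounded, such that $\sum_{x\in B_t}h(x)\ne0$ whenever $B_t\neq\emptyset$.
\end{lemma}
\begin{proof}
View the sets as vectors over $\mathbb F_2$. Let $I$ be a nonempty set of nodes whose vectors are distinct and nonzero. The condition $\sum_{t\in J}B_t=0$ is an \mso property of $J$, so it is checked by an automaton with a bounded number $c$ of states.

Consider a subtree. Suppose that $t,t'\in I$ lie in it, that $\{t\}$ and $\{t'\}$ give the same state at its root, and that $B_t$ is spanned by the vectors of nodes of $I$ outside it. Then the same linear combination equals $B_{t'}$, so $t=t'$. Hence at most $c$ of the vectors inside are spanned by those outside.

If $|I|>c$, apply this to a minimal subtree with more than $c$ nodes of $I$. We get a linear functional $\lambda$ that is nonzero on at least one and at most $2c+1$ vectors from $I$. Such a functional obviously exists for $|I|\le c$ as well. By induction on $|I|$, take a map $h$ that works for the vectors killed by $\lambda$. If $2^d>2c+1$, then $h+a\lambda$ works for all of $I$, for some $a\in\mathbb F_2^d$.
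\end{proof}

The lemma extends to boundedly many formulas by taking products.

\subparagraph*{Clusters.}
A \emph{cluster} is a union of parts. A set \emph{bisects} a cluster if it contains more than $n$ of its centres and omits more than $n$ of them. A cluster has \emph{level} at most $w$ if every simple set that bisects it splits at most $w$ of its parts.

\begin{lemma}\label{lem:round}
Let $0\le w\le n$. There is a formula which, given a cluster $A$ of level at most $w$ and a suitable colouring of $A$ with boundedly many colours, defines in the structure a partition of $A$ into clusters of level at most $w-1$.
\end{lemma}

Before proving the lemma, we deduce the proposition. The universe has level at most $n$. Apply the lemma $n+1$ times, each time to all current clusters in parallel. This is possible because the clusters are disjoint. At the end, no simple set bisects a cluster. A cluster with more than $3n$ parts would be bisected by a minimal $V_t$ containing more than $n$ of its centres. So every cluster has at most $3n$ parts, and one more colouring tells them apart.

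\begin{proof}[Proof of Lemma~\ref{lem:round}]
We only consider parts contained in $A$. Let $\Mm$ be the family of simple sets that bisect $A$ and split exactly $w$ parts. A set gives each part one of the labels \emph{in}, \emph{out} or \emph{split}. It \emph{distinguishes} two parts if one is in and the other is out.

The labellings that come from $\Mm$, written at the centres, are definable on $T$ with $A$ as a parameter. Fix a deterministic bottom-up automaton for them. Let $t$ be an ancestor of the centre of a part $P$. The \emph{profile} of $P$ at $t$ is the set of pairs $(q,b)$, with $b\in\{\text{in},\text{out}\}$, such that some labelling from $\Mm$ has state $q$ at $t$ and gives label $b$ to $P$. The profile is \emph{rigid} if no state occurs with both labels. Labellings with the same state at $t$ can exchange their portions below $t$. This gives the following facts.
\begin{itemize}
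\item If a profile is not rigid at $t$, then it is not rigid above $t$.
\item Parts with equal profiles at $t$ have equal profiles above $t$.
\item Parts with the same rigid profile at $t$ are not distinguished by $\Mm$.
\end{itemize}

We colour the parts in two ways. Call two parts \emph{twins} if they are equal or have the same rigid profile at some node. This is an equivalence relation. A twin class \emph{visits} a node if one of its members has a rigid profile at a child of that node. The nodes visited by a class form a subtree, and each node is visited by boundedly many classes. Choose the first colouring so that different classes visiting a common node have different colours.

Suppose that $P$ has a profile that is not rigid, and let $t(P)$ be the lowest node where this happens. There are sets $Y^0_P,Y^1_P\in\Mm$ that label $P$ with out and in, respectively, and give equal labels to all parts whose centres are outside $V_{t(P)}$. Take the lexicographically least such pair, so that it is definable on $T$ from the centre of $P$. At most $2w$ parts are split by these two sets. Choose the second colouring so that these parts and $P$ have pairwise different colours, for every $P$. It exists by Lemma~\ref{lem:hash}, applied to two-element sets of centres. From now on the colour of a part, and of its elements, is the pair of these two colours.

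Apply Lemma~\ref{lem:hash} once more. For each $Y^b_P$ and each part $Q$ that it splits, use the set of elements of $Q$ that $Y^b_P$ separates from the centre of $Q$. These sets contain no centres. We can therefore redefine the resulting map $h$ on centres so that it sums to zero on every part. After this change, the sum of $h$ over $Y^b_P\cap Q$ is nonzero for all such $Y_P^b$ and $Q$.

A set $Y$ \emph{shows} a colour $c$ if the sum of $h$ over the elements of $Y\cap A$ with colour $c$ is nonzero. In this case $Y$ splits a part of colour $c$. Call $Y$ \emph{certified} if it is simple, bisects $A$, and shows $w$ colours. This is expressible in the coloured structure, and all the sets $Y^b_P$ are certified. Since $A$ has level at most $w$, a certified set splits no part whose colour it does not show.

Put two elements of $A$ in the same class if they have the same colour $c$, and no certified set that does not show $c$ separates them. By the previous sentence, the classes are clusters.

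We claim that $\Mm$ distinguishes no two parts $P,Q$ of the same class. Let $t$ be the least common ancestor of their centres. If both have rigid profiles at the respective children of $t$, then they are twins by the first colouring, and we are done. Otherwise, say, $t(P)$ is strictly below $t$. The sets $Y^0_P,Y^1_P$ then give $Q$ the same label. By the second colouring, they neither split $Q$ nor show its colour. One of them distinguishes $P$ from $Q$, which contradicts the definition of the classes.

Finally, suppose that a simple set bisects a class and splits at least $w$ of its parts. Then it belongs to $\Mm$. It splits at most $n$ parts, so it distinguishes two parts of the class, contradicting the claim.
\end{proof}

\section{Decoding}

In this section we prove Proposition~\ref{prop:decode}. For relations on elements, a result of this kind is due to Boja\'nczyk and Ohlmann~\cite{rank}. The difficulty is at nodes with many children, and it is handled by the following lemma. The lemma is a variant of Szegedy's description of functions that have bounded communication complexity under every partition of the input~\cite{szegedy}.

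\begin{lemma}\label{lem:commutative}
Let $F$ be a function on $\{1,\ldots,k\}^I$ for which every subset of $I$ has rank at most $k$. Then $I$ can be coloured with boundedly many colours so that $F$ depends only on the number of occurrences of each letter in each colour, counted exactly below $k$, and modulo $k!$ from $k$ on.
\end{lemma}
\begin{proof}
Give two coordinates the same colour if exchanging them preserves $F$. This is an equivalence relation. Suppose that it has very many classes. By Ramsey's theorem, there is a long sequence of coordinates of different colours in which all subsequences of the same length induce the same equivalence $\sim$ on words. We may assume this for all lengths up to any given constant. The relation $\sim$ has the following properties.
\begin{enumerate}
\item[(a)] Inserting the same letter at the same position preserves equivalence.
\item[(b)] At each position, some letter can be inserted so as to preserve inequivalence.
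\item[(c)] There are at most $k$ classes of each length, and $ab\not\sim ba$ for some letters $a,b$.
\end{enumerate}
Insert many letters on both sides of $ab$ and $ba$ using (b). Then use (a) to keep only a most frequent letter on each side. For a large constant $N$, this gives letters $x,y$ with $x^Naby^N\not\sim x^Nbay^N$.

By (c), we have $x^pay^{k-p}\sim x^{p+d}ay^{k-p-d}$ for some $p$ and some $1\le d\le k-p$. By (a), this rule can be applied to scattered subwords. Applying it repeatedly to the displayed letter $a$, we obtain, for some $e$ with $2k+2\le e\le 3k+2$,
\[
x^Naby^N\sim x^{N+1}bx^{e-1}ay^{N-e},\qquad
x^Nbay^N\sim x^Nbx^eay^{N-e}.
\]
Likewise, two of the words $x^pbx^{k-p}$ are equivalent. By (a), a letter $b$ in a block of $x$'s can therefore jump any distance that is at least $k$, provided that $k$ letters $x$ remain on each side of the jump. Moving $b$ to position $N+k+2$ makes the two right-hand sides equal. This contradiction shows that there are boundedly many colours.

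Within a colour, $F$ is symmetric. For letters $a,b$, two of the configurations $a^pb^{k-p}$ on $k$ coordinates of this colour are equivalent. Hence $k!$ occurrences of $a$ can be changed into $b$, as long as both letters occur at least $k$ times before and after. Such changes connect any two inputs that have the same counts in the sense of the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decode}]
Every subtree of $\Gamma$ has bounded rank. Number its classes of configurations, and call them the states of its root. The state of a node is a function of the configuration at that node and the states of its children. Every union of child subtrees is a side, so Lemma~\ref{lem:commutative} applies to this function for each fixed configuration at the node. Colour the children by the common refinement of the resulting colourings. Store at the node the table that computes its state from the counts, and store at the root the values of $F$. A formula with modulo counting can now guess the states and check them against the tables.
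\end{proof}

\section{Recognisability and matroids}

We close the main text with three consequences. Recall from~\cite[Section 5]{category} that a language contained in a class $\Cc$ is \emph{recognisable} if its inverse image under every \mso transduction from trees to $\Cc$ is definable. Definable languages are recognisable.

\begin{corollary}\label{cor:reco}
Let $\Cc$ be an \mso definable class. Every recognisable language in $\Cc$ that has bounded \mso width is definable. Moreover, all recognisable languages in $\Cc$ are definable if and only if $\Cc$ has bounded \mso width.
\end{corollary}
\begin{proof}
Take the encoding and decoding from Corollary~\ref{cor:conjecture} for the width of the language, and filter the decoding so that its outputs are in $\Cc$. The trees that decode to members of the language form a definable set. A structure belongs to the language if and only if it has an encoding in this set, which is a definable condition. The failure of definability for unbounded width is proved in~\cite[Section 5]{category}.
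\end{proof}

The next corollary is the conjectured extension of the main theorem of~\cite{rank}.

\begin{corollary}\label{cor:rank}
Consider a set of pairs $(A,B)$ of structures over two fixed vocabularies, where $A$ and $B$ have the same universe and the structures $A$ have bounded \mso width. The following are equivalent.
\begin{enumerate}
\item Sets of bounded rank in $A$ have bounded rank in $B$.
\item Fixed formulas define $B$ in a colouring of $A$ with boundedly many colours.
\end{enumerate}
\end{corollary}
\begin{proof}
The second item implies the first by Lemma~\ref{lem:basic}. Conversely, a tight tree of $A$ is definable in a colouring of $A$. Its sides have bounded rank in $B$, so Proposition~\ref{prop:decode} applies to $B$.
\end{proof}

\subparagraph*{Matroids.}
View a matroid as the hypergraph of its independent sets. Its width in our sense is, up to a function, the decomposition-width of~\cite{pigeonhole}. Theorem~\ref{thm:main} covers all matroids for which this is bounded, whether or not they are representable. In the representable case we obtain the following extension of~\cite{pathwidth}.

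\begin{corollary}
For every finite field and every $k$, the matroids that are representable over the field and have branchwidth at most $k$ have definable tree decompositions. A language of such matroids is recognisable if and only if it is definable.
\end{corollary}
\begin{proof}
The class has bounded \mso width~\cite[Section 6]{category}. It is definable, because it has finitely many excluded minors: there are finitely many for branchwidth at most $k$~\cite{ggrw}, and finitely many of branchwidth at most $k$ for representability~\cite{rota}. Apply Corollaries~\ref{cor:conjecture} and~\ref{cor:reco}.
\end{proof}

\appendix
\section{Tight trees}\label{ap:tight}

In this appendix we prove Proposition~\ref{prop:tight}. Fix a structure and a binary decomposition $T$ of width $k$.

The proof reduces to a part of $T$ in which all long paths look alike. Along such a path, the elements fall into short components and a few long strands, which play the role of the components of a flipped graph in~\cite{linear}. A single strand follows the branching of $T$. Several strands that cannot be pulled apart must run around $T$, as in Example~\ref{ex:path}, and can then be arranged in a line.

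\subsection{Schemes}

A \emph{scheme} for a set $Z$ is a tree in which every node carries a possibly empty \emph{bag}, so that the bags partition $Z$. Sides and norms are as in Definition~\ref{def:tight}, with each node standing for its bag. There is no condition on the bags of the removed nodes. The scheme is \emph{tight} if $Z$ and all sides have bounded rank, and sets of bounded rank have bounded norm. In a tight scheme, bags have bounded rank, and sets of bounded rank split boundedly many bags.

\begin{lemma}\label{lem:schemes}
The following operations preserve tightness.
\begin{enumerate}
\item \emph{Restriction.} Intersect all bags with a set of bounded rank.
\item \emph{Substitution.} For any number of nodes, attach to the node a tight scheme for its bag, and empty the bag.
\item \emph{Rounding.} Take a family of disjoint nonempty subsets of $Z$, each of bounded rank, such that sets of bounded rank split boundedly many members. Move each member entirely into one of the bags that it meets.
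\end{enumerate}
Also, every tight scheme can be replaced by one that has the same nonempty bags and no empty ones.
\end{lemma}
\begin{proof}
Restriction is immediate from Lemma~\ref{lem:basic}. After substitution, each side is a Boolean combination of boundedly many old sides and bags, and $Z$. To bound the norm of $X$, take a set $R$ that witnesses its old norm, and add witnesses in the schemes attached to nodes of $R$.

Rounding changes a side only on the boundedly many members that it splits. To bound the norm of $X$, add to $R$ the nodes that receive members split by $X$.

For the last statement, move each bag to a new leaf attached to its node. Repeatedly delete empty leaves, and suppress nodes of degree two. This preserves tightness. Apart from the trivial case of at most two bags, we can now root the tree so that every inner node has at least two children. From each inner node, go to its second child and then follow first children to a leaf. These paths are edge-disjoint and end at different leaves. Move the bag of each such leaf to the start of its path, and delete the leaf. Each node lies on at most two paths, so each side changes by at most two bags. To bound norms, add to $R$ the starts of the paths that meet $R$.
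\end{proof}

A \emph{fragment} is a connected set of inner nodes of $T$. Its \emph{exits} are the children of its nodes that lie outside it. A set is \emph{resolved}, with respect to a fragment, if it has a tight scheme in which every bag is contained in $V_t$ for some exit $t$.

\begin{lemma}\label{lem:fragment}
For every fragment with root $r$, the set $V_r$ is resolved.
\end{lemma}

Proposition~\ref{prop:tight} follows by taking all inner nodes and removing the empty bags.

Lemma~\ref{lem:fragment} is trivial for a single node. Suppose that a fragment consists of boundedly many layers, each made of fragments that satisfy the lemma with common bounds and are rooted at exits of the previous layer. Then the whole fragment satisfies the lemma, by restriction and substitution. We call this \emph{stacking}.

\subsection{Loops}

The following lemma will be used in place of submodularity. Its point is that the bound in the conclusion does not depend on $X$.

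\begin{lemma}\label{lem:gap}
Let $F$ have at most $\kappa$ values, let $X$ have bounded rank, and let $W_1,W_2,\ldots$ be disjoint sets of rank at most $\kappa$. Then $X\cap W_i$ has rank at most $\kappa^{\kappa^2}$ for all but boundedly many $i$.
\end{lemma}
\begin{proof}
For each $i$, choose configurations $z_{i,c}$ outside $W_i$, for $1\le c\le\kappa^2$, that together distinguish all $W_i$-classes. Write $x_{i,c}$ and $y_{i,c}$ for their parts inside and outside $X$. For a configuration $b$ on $W_i\setminus X$, let $\beta_i(b)$ be the tuple of classes of the configurations $b\,y_{i,c}$ on the complement of $X$. There are boundedly many possible ranges for $\beta_i$. Hence for all but boundedly many $i$, there is $j\ne i$ such that $\beta_j$ has the same range.

Fix such $i,j$. Given $b$, choose $b'$ with $\beta_j(b')=\beta_i(b)$. For every configuration $a$ on $X\cap W_i$,
\[
F(a\,x_{i,c}\;b\,y_{i,c})=F(a\,x_{i,c}\;b'\,y_{j,c}).
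\]
On the right, the configuration on $W_i$ consists of $a$ and the restriction of $y_{j,c}$. Thus the $W_i$-classes of these $\kappa^2$ configurations determine the left side for all $b$ and $c$. They therefore determine the class of $a$.
\end{proof}

\subparagraph*{Terms and contexts.}
The labels of $T$ are \emph{reduced}: all maps are surjective, and each table has distinct rows and distinct columns. A \emph{term} is any binary tree with reduced labels, in which each node has at most $k$ states and the state sets match along edges. A \emph{context} is a term with one hole, and contexts are multiplied by plugging the second into the first. For a node $s$ strictly above $t$, we write $C(s,t)$ for $T_s$ with a hole in place of $T_t$.

A term maps configurations on its leaves to states, and a context maps them to functions on states. This defines rank in every term and context. A \emph{portion} is a subterm or a subcontext, identified with its set of leaves. Portions have rank at most $\kappa=k^k$. A subset of a portion has the same rank in the portion as in the whole. Indeed, reduced labels ensure that every state at a hole can be reached, and that any two states at a root can be distinguished from outside.

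A \emph{marking} is a set of leaves. A marked context is a \emph{loop} if the ranks of the markings of its powers have a finite supremum. A marked term is \emph{repeatable} if it occurs as a subterm, not containing the hole, of some loop. Let $k^*=\kappa^{\kappa^2}$.

\begin{lemma}\label{lem:loops}
\begin{enumerate}
\item The loops on a given context form a Boolean algebra. If $\alpha\beta$ is a loop, then so is $\beta\alpha$.
\item In a power of a loop, the marking of every portion has rank at most $k^*$.
\item If a marked context of bounded rank is a product of sufficiently many factors, then some product of consecutive factors is a loop.
\item If $X$ has bounded rank, then among any pairwise incomparable nodes $t$, all but boundedly many have $X\cap V_t$ repeatable on $T_t$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first item follows from Lemma~\ref{lem:basic}. The second follows from Lemma~\ref{lem:gap}, applied to many copies of the portion.

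For the third, all products of consecutive factors have rank at most some bounded $r$. Consider \mso types of a quantifier depth that can express this bound and the matching of state sets. By Ramsey's theorem, some product has an idempotent type. All its powers have rank at most $r$.

For the fourth, among many incomparable nodes of a binary tree, many branch off a single path at different places. Apply the third item along that path.
\end{proof}

Fix a quantifier depth $q$ that can express the matching of state sets and having rank at most $k^*$. The \emph{type} of a marked term or context is its theory of depth $q$, without counting. Types are compatible with composition, so by item 2, being a loop depends only on the type. Fix $L\ge2$ such that among any $L$ consecutive marked contexts, some product of consecutive ones has an idempotent type.

Unmarked terms or contexts are \emph{equivalent}, written $\equiv$, if they have the same theory of depth $q+1$. We will repeatedly use the following \emph{replacement principle}. If a portion is replaced by an equivalent one, then any marking can be redefined on that portion without changing the type of the whole. If the portion was unmarked, then it can stay unmarked.

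\subsection{Homogeneous trees}

Apply Colcombet's theorem~\cite{colcombet} to the finite semigroup of equivalence classes of contexts. It gives a map from the nodes of $T$ to a bounded range of integers with the following property. Suppose that $s$ is strictly above $t$, and $s'$ strictly above $t'$. If these nodes lie on one branch and have the same value, and no node between them has a smaller value, then
\begin{equation}\label{eq:absorb}
C(s,t)\,C(s',t')\equiv C(s,t).
\end{equation}

We prove Lemma~\ref{lem:fragment} by downward induction on the least value $\ell$ in the fragment. The nodes of value $\ell$ in the fragment form a forest. The \emph{block} of such a node consists of itself and those descendants in the fragment that can be reached without meeting another node of value $\ell$. Blocks satisfy the lemma, by induction and stacking, and so does the part above the forest. By stacking again, it is enough to treat the fragment below a node $r$ that is a child, in the forest, of a root $r_0$.

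Let $S$ be the subtree of the forest at $r$. Equation~\eqref{eq:absorb} holds throughout $S$, also across different branches, because for $E=C(r_0,r)$ we have
\[
C(s,t)C(s',t')\equiv C(s,t)\,E\,C(s',t')\equiv C(s,t)\,E\equiv C(s,t).
\]
From now on, children, paths and distances refer to $S$. The \emph{position} of an element $u$ is the lowest $t\in S$ with $u\in V_t$. A set is \emph{local} if it has bounded rank and the positions of its elements are at bounded distance from each other. Local sets are resolved, by stacking and restriction.

\subsection{Words}

An \emph{arc} is any context equivalent to $C(s,t)$ for some $s,t\in S$. By~\eqref{eq:absorb}, a product of arcs is equivalent to its first factor. A \emph{word} is a product $w=C_1\cdots C_n$ of at least two arcs. Each descending path in $S$ of length at least two gives a word.

Two elements of $C_1\cdots C_{n-1}$ are \emph{linked} if no loop on $w$ separates them. The equivalence classes of this relation are the \emph{classes} of $w$. Every union of classes extends to a loop, and so has rank at most $k^*$.

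\begin{lemma}\label{lem:words}
Let $w=C_1\cdots C_n$ be a word.
\begin{enumerate}
\item Elements of $C_i\cdots C_{j-1}$ are linked in $w$ if and only if they are linked in $C_i\cdots C_j$. Linking is also unchanged if a portion containing neither element is replaced by an equivalent one.
\item If $n\ge4$, then each class either meets all of $C_1,\ldots,C_{n-1}$, or lies in two consecutive arcs. We call it a \emph{strand} or a \emph{short class}, respectively.
\item If $w$ contains two disjoint copies of a two-arc word $A_1A_2$, then each strand has the same trace on both copies of $A_1$.
\item For every marking $X$ of bounded rank, there is a bounded set of indices such that, whenever the interval $[i,j]$ avoids it, $X$ separates no linked elements of $C_i\cdots C_{j-1}$.
\item The star whose leaves carry the classes is a tight scheme. There are boundedly many strands.
\end{enumerate}
\end{lemma}
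\begin{proof}
1. The second statement is the replacement principle. For the first, rotate $w$ so that it starts with $C_i$, and replace $C_j\cdots C_nC_1\cdots C_{i-1}$ by $C_j$.

2. Let $Y$ be a loop that contains $u\in C_i$ and is empty on some arc $C_j$. Let $C_l$ be neither equal nor cyclically adjacent to $C_i$. Rotate $w$ into the form $C_i\,B\,C_l\,B'$. Write its cube, marked with copies of $Y$, as $C_i\,E\,C_j\,E'$, using the middle copy of $C_j$. Replace the unmarked $C_j$ by the unmarked $C_jC_lB'$. Then replace $EC_j$ by $B$, and $B'E'$ by $B'$. This gives a loop on $w$ that contains $u$ and is empty on $C_l$. Hence an atom of the algebra of loops either meets all arcs, or has any two of its elements in equal or cyclically adjacent arcs.

3. Let $v$ be the word from the first copy of $A_1$ up to, but excluding, the second. The trace of the strand on the first copy extends to a loop on $v$. The square of this loop has that same trace on both copies of $A_1$ in $vv$. By item 1, it contains the trace of the strand on the second copy. Both traces are classes of $A_1A_2$, so they are equal.

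4. Call $[i,j]$ a \emph{violation} if $X$ separates linked elements of $C_i\cdots C_{j-1}$. If there were many disjoint violations, then Lemma~\ref{lem:loops}(3) would give a loop containing one, contradicting item 1. So boundedly many indices meet all violations.

5. A marking determines a matrix, indexed by the configurations inside and outside it, whose entries are the computed functions on states. Being a loop depends only on this matrix with repeated rows and columns removed. Loops have rank at most $k^*$, so only finitely many such matrices arise. The partition into classes is therefore defined by a fixed formula, with a parameter, in the structure described by $w$. Apply Lemma~\ref{lem:basic}(3). Finally, $C_1$ splits every strand.
\end{proof}

Suppose that the nodes of $S$ that have children lie on one path. Extend this path by one child, and consider its word; if the path is too short, then $V_r$ is local. Each arc is local, and so is the set of elements in no class. For each class, the path whose bags are its intersections with the arcs is a tight scheme, by item 4. Substitute these paths into the star from item 5, and resolve their bags. This resolves $V_r$.

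If the original fragment is a path, then no other case occurs in the induction. So Lemma~\ref{lem:fragment} is now proved for paths, in decompositions of every width. This has the following consequence.

\begin{lemma}\label{lem:chain}
Let $\emptyset=Z_0\subseteq Z_1\subseteq\cdots\subseteq Z_n$ have bounded rank. If all differences $Z_{i+1}\setminus Z_i$ are resolved, then so is $Z_n$.
\end{lemma}
\begin{proof}
Hang the differences, and the complement of $Z_n$, along a path. Decompose each of them by the restriction of $T$. This is a new binary decomposition of bounded width. Apply Lemma~\ref{lem:fragment} to the path, restrict to $Z_n$, and substitute.
\end{proof}

\subsection{Forks}

From now on, $S$ has two incomparable nodes $t_1,t_2$ with children $t_1',t_2'$. Let $G$ be $T_r$ with holes at $t_1'$ and $t_2'$.

Call a term $U$ \emph{good} if $CU\equiv CT_r$ for every arc $C$. By~\eqref{eq:absorb}, the terms $T_t$ for $t\in S$ are good, and an arc applied to a good term is good. Each hole of $G$ has an arc directly above it that avoids the other hole. Therefore $G[\hole,U]$ and $G[U,\hole]$ are arcs for all good $U$.

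The next two lemmas compare linking along paths that go in different directions.

\begin{lemma}\label{lem:persist}
Let $w=C_1\cdots C_n$ be a word, and $Y$ a repeatable marking of a term $wU$. Then $Y$ separates no linked elements of $C_{L+1}\cdots C_{n-L-1}$.
\end{lemma}
\begin{proof}
Suppose that $Y$ separates linked elements $u,v$ there. Choose a factor $E$ among the first $L$ arcs, and a factor $E'$ among the last $L$ arcs, whose markings $e,e'$ have idempotent types. These markings have rank at most $k^*$, so they are loops. Let $B$ be the factor between them, with marking $\beta$.

By replacement, there is a marking $\hat e$ of $EBE'$ with the type of $e$, and a marking $\hat e'$ of $E'EB$ with the type of $e'$. Both are loops, so neither separates $u$ from $v$. For any $N$ and $0\le a\le N$, the marking
\[
\hat e^{\,a}\;e\,\beta\;(\hat e')^{N-a}\;e'
\]
of $(EBE')^{N+1}$ has the type of $e\beta e'$. It separates the copy of $u,v$ with index $a$, and no other copy. Substitute these markings for $e\beta e'$ in the loop that witnesses repeatability. We get $N+1$ loops on a common context. Their symmetric difference is a loop. Its restriction to $(EBE')^{N+1}$ has rank at most $k^*$ and separates every copy of $u,v$. For large $N$ this contradicts Lemma~\ref{lem:words}(4).
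\end{proof}

A \emph{fork} is a context with two holes of the form $\Delta=A\,M[C\hole,C'\hole]$. Here $A$ is a word of four arcs, $C$ and $C'$ are arcs, and $M[\hole,C'U]$ and $M[CU,\hole]$ are arcs for all good $U$. For good $U,U'$, the fork has a \emph{first word} $A\,M[\hole,C'U']\,C$ and a \emph{second word} $A\,M[CU,\hole]\,C'$. By Lemma~\ref{lem:words}(1), linking among the elements of $AM$ in these words does not depend on $U,U'$.

\begin{lemma}\label{lem:fork}
Let $Z$ be a class of the first word that is disjoint from $C'U'$. Let $Y$ be a class of the second word such that $Z$ splits $Y\cap AM$. Then $Y$ and $Z$ are strands with the same trace on the first arc of $A$.
\end{lemma}
\begin{proof}
Suppose not, and choose $u\in Y\cap Z$ and $v\in Y\setminus Z$ in $AM$. For a large $n$, define good terms
\[
\Theta_0=T_r,\qquad \Theta_i=\bigl(\Delta[\hole,\Theta_{i-1}]\bigr)^{m_i}\,T_r\quad(1\le i\le n),
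\]
where each $m_i$ is much larger than the previous ones. Extend $Z$ to a loop, and replace the unmarked $C'U'$ by $C'\Theta_{i-1}$. A power of this loop is a set $Z_i\subseteq\Theta_i$ of rank at most $k^*$. In each of the $m_i$ displayed copies of $\Delta$, it contains $u$ and omits $v$. It is disjoint from the copies of $\Theta_{i-1}$.

A sequence $\bar\jmath=(j_n,\ldots,j_1)$ with $1\le j_i\le m_i$ determines a word in $\Theta_n$. In $\Theta_i$, this word passes through the first hole of $j_i-1$ copies of $\Delta$, and then \emph{turns} into the second hole of the next copy. Let $X_{\bar\jmath}$ be the union of the classes of this word that contain the $n$ turning copies of $u$. It has rank at most $k^*$ and contains the turning copies of $v$.

The set $X_{\bar\jmath}$ contains $u$ in no copy of $\Delta$ that the word passes without turning. Otherwise that copy of $u$ would be linked to a turning copy, and their class would be a strand. Then $Z$ and $Y$ would both be strands, with the same trace on the first arc by Lemma~\ref{lem:words}(3).

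We modify these sets from the top down. At stage $i$, we have fixed $j_n,\ldots,j_{i+1}$, and hence a copy of $\Theta_i$. For each remaining sequence $(j_i,\ldots,j_1)$ we have a set $W_{j_i\cdots j_1}$ of rank at most $k^*$. It agrees with $X_{\bar\jmath}$ on this copy of $\Theta_i$, and separates $u$ from $v$ at the $n-i$ turns above. At stage $n$, we take the sets $X_{\bar\jmath}$ themselves.

By Lemma~\ref{lem:basic}(2), the set $Z_i$ in the current copy has bounded rank with respect to the property ``has rank at most $k^*$''. Since $m_i$ is large, there are $j<j'$ such that $W_{j\tau}\cap Z_i$ and $W_{j'\tau}\cap Z_i$ are equivalent for this property, simultaneously for all $\tau=(j_{i-1},\ldots,j_1)$. Therefore
\[
W_\tau=(W_{j'\tau}\cap Z_i)\cup(W_{j\tau}\setminus Z_i)
\]
has rank at most $k^*$. It agrees with $W_{j\tau}$ on the $j$-th copy of $\Theta_{i-1}$ and at the earlier turns. In the $j$-th copy of $\Delta$, it contains $v$ and omits $u$. So we can fix $j_i=j$ and continue.

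At the end, a set of rank at most $k^*$ separates linked elements at $n$ disjoint places of one word. This contradicts Lemma~\ref{lem:words}(4).
\end{proof}

\subparagraph*{Floating sets.}
Fix a word $w_0=A\,G[\hole,T_r]\,C'$, where $A$ consists of four arcs and $C'$ is an arc. A subset of $V_r$ is \emph{floating} if it is a union of classes of $w_0$. Let $H$ be the largest floating set.

A \emph{spine} is a descending path in $S$ that starts at $r$, identified with its word. Its \emph{interior} consists of all its arcs except the last $L+1$.

\begin{lemma}\label{lem:float}
\begin{enumerate}
\item Let $t\in S$ and $Y\subseteq V_t$. If $Y$ is a repeatable marking of $CT_t$ for some arc $C$, then $Y$ is floating.
\item In the interior of a spine, $H$ is disjoint from all strands.
\item A short class of a spine that avoids the first arc and the last two arcs is floating.
\end{enumerate}
\end{lemma}
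\begin{proof}
1. For each of the $N$ copies of $T_t$ inside the copies of $w_0$, the term $Cw_0^NT_r$ can be written as $CC''T_t$ with $C''$ an arc. Marking only that copy with $Y$ gives the type of the marked term $CT_t$. Substitute these $N$ markings into the loop that witnesses repeatability, and take the union. The $N$-th power of $w_0$ marked with $Y$ then has rank at most $k^*$. Hence $Y$ is a loop on $w_0$.

2. The set $H$ is a repeatable marking of $CT_r$, where $C$ is the arc above the second hole of $G$. Replace the unmarked $C$ by $C^{L+1}$. By Lemma~\ref{lem:persist}, $H$ separates no linked elements in the last copy of $C$ and the interior of the spine. It is empty on that copy of $C$, which every strand meets.

3. Let $Z$ be the short class. Write the spine as $BC$, where $C$ is its last arc, running from $t$ to $t'$. Consider the fork $A\,G[C'\hole_2,\,BC\hole_1]$, with $T_{t'}$ as the term for the first hole. Then $Z$ is a short class of its first word, and its second word is $w_0$.

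Let $Y$ be a class of $w_0$ that meets $Z$. By Lemma~\ref{lem:fork}, $Y\setminus V_t\subseteq Z$. In particular $Y$ is empty on the arc above $t$, so $Y\cap V_t$ is floating by item 1. Since $Y$ is a single class and has elements outside $V_t$, this intersection is empty. Thus $Y\subseteq Z$, and $Z$ is a union of classes of $w_0$.
\end{proof}

By stacking, it is enough to resolve $V_s$ for each node $s$ at distance four from $r$. Fix $s$.

Each class of $w_0$ contained in $H$ has a local intersection with $V_s$. Indeed, suppose that two of its elements in $V_s$ have distant positions. Then one of them, say $u$, lies in the interior of the spine that ends at the position of the other. By Lemma~\ref{lem:float}, the class of $u$ in this spine is short and floating. It separates the two elements, which is impossible.

So $H\cap V_s$ is resolved, by Lemma~\ref{lem:words}(5), restriction and substitution. It remains to resolve $V_s\setminus H$.

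\subsection{Bundles}

From now on, all spines pass through $s$, so they share their first four arcs. The \emph{name} of a strand is its trace on the first arc. All these spines have the same bounded set of names, by Lemma~\ref{lem:words}.

\begin{definition}
Let $c$ be $s$ or a descendant of $s$, and let $I$ be a set of names. A \emph{bundle} at $c$ with names $I$ is a set $K\subseteq V_c\setminus H$ of bounded rank with the following property. For every spine through $c$, the set $K$ agrees with the union of the strands named in $I$ on those elements of $V_c$ that lie in the interior.
\end{definition}

By Lemma~\ref{lem:float}, $V_s\setminus H$ is a bundle at $s$. The following lemma therefore completes the proof of Lemma~\ref{lem:fragment}.

\begin{lemma}\label{lem:bundle}
Every bundle is resolved.
\end{lemma}

We first describe how bundles arise. Call a node \emph{high} if a descending path of length $L+1$ starts at it. Write $x^\uparrow$ for the ancestor of $x$ at distance $L+2$.

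\begin{lemma}\label{lem:subbundle}
Let $x$ be high, with $x^\uparrow$ equal to or below $s$. Let $Y\subseteq V_s\setminus H$ be a repeatable marking of $T_{x^\uparrow}$. Then $Y\cap V_x$ is a bundle at $x$, of rank at most $k^*$, whose names are those of the strands that $Y$ meets in the two arcs above $x$. If there are no such names, then $Y\cap V_x=\emptyset$.
\end{lemma}
\begin{proof}
Take a spine that continues for at least $L+1$ arcs below $x$. By Lemma~\ref{lem:persist}, $Y$ is a union of classes on its interior, starting two arcs above $x$. These classes are strands, because $Y$ avoids $H$. Their names can be read from the first of these two arcs, where linking does not depend on how the spine continues below $x$. If there are no names, then $Y$ is empty on the arc above $x$. In that case $Y\cap V_x$ is floating by Lemma~\ref{lem:float}(1), and hence empty.
\end{proof}

We prove Lemma~\ref{lem:bundle} by induction on the number of names. Let $K$ be a bundle at $c$ with names $I$. If $I$ is empty, then $K$ avoids the interior of every spine through $c$, and so it is local.

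\subparagraph*{One name.}
Suppose $|I|=1$. We begin with an observation.
\begin{quote}
$(*)$ Let $X$ have bounded rank. Among any pairwise incomparable nodes $z$ below $c$, all but boundedly many have the following property: $X$ is constant on $K\cap V_x$ for every high $x$ with $x^\uparrow=z$.
\end{quote}
Indeed, by Lemma~\ref{lem:loops}(4), both $K\cap X$ and $K\setminus X$ are repeatable on all but boundedly many $T_z$. Only one of them meets the strand above $x$, so the other is empty on $V_x$ by Lemma~\ref{lem:subbundle}.

Call a node \emph{chosen} if it is $c$, or a high descendant of $c$ whose distance from $c$ is divisible by $2L+4$. The \emph{successors} of a chosen node are the chosen nodes at distance $2L+4$ below it. We construct, for every chosen $x$, a tight scheme $\Gamma_x$ for $K\cap V_x$ such that:
\begin{enumerate}
\item[(a)] each bag lies below an exit of the fragment, or in $V_y$ for a successor $y$ of $x$;
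\item[(b)] no bag splits $K\cap V_{y'}$, when $y'$ is a successor of a successor of $x$.
\end{enumerate}
Stacking and restriction give a scheme with property (a), and we may assume that it has no empty bags. We round it twice to obtain (b).

For each successor $y$, choose a bounded set $R_y$ of nodes of the scheme that witnesses the norm of $V_y$. The \emph{cells} of $y$ are the following subsets of $V_y$: the bags of nodes in $R_y$, and the unions of bags over components that remain after removing $R_y$. Every union of cells of $y$ has bounded rank. To see this, note that the components with a single neighbour in $R_y$ group into boundedly many sides. There are boundedly many other components, and each is an intersection of boundedly many sides.

Since bags are nonempty, each node of the scheme contributes to at most one cell. A set of norm $n$ therefore splits at most $n$ cells in total. Round with respect to all cells. Now the nonempty bags inside $V_y$ are exactly the cells of $y$.

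Call a node $z$ at distance $L+2$ below $y$ \emph{bad} if some successor $y'$ of $y$ lies below $z$ and $K\cap V_{y'}$ meets two cells. Fix one such $y'$ for each bad $z$. A random union of cells of $y$ splits each of these sets $K\cap V_{y'}$ with probability at least $1/2$. By $(*)$, there are boundedly many bad nodes below each $y$. Applying $(*)$ to the nodes $y$ now shows that a set of bounded rank splits boundedly many of the sets $K\cap V_z$ with $z$ bad. Round with respect to these sets. This gives (b) and keeps (a).

Next we assemble the schemes $\Gamma_x$. The set $K$ is a \emph{piece} at $c$. If $P$ is a piece at $x$, let $\Gamma_P$ be the restriction of $\Gamma_x$ to $P$. The nonempty bags of $\Gamma_P$ inside $V_y$, for a successor $y$, are pieces at $y$; we call them the children of $P$. By (b) and induction, $P$ does not split $K\cap V_y$, so each child is an entire bag of $\Gamma_x$. Thus all pieces have bounded rank, and the schemes $\Gamma_P$ are tight with common bounds.

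Starting from $\Gamma_K$, substitute $\Gamma_P$ for every other piece $P$. All bags of the resulting scheme lie below exits. Each side is a union of a side of some $\Gamma_P$, possibly one of its bags, and possibly $K\setminus P$. So sides have bounded rank. Since the substitutions are nested to unbounded depth, we must still bound the norms.

Let $X$ have bounded rank. The pieces split by $X$ form a subtree of the tree of pieces, and this subtree has bounded degree. Consider one of its root-to-leaf paths $P_0\supseteq P_1\supseteq\cdots$, at nodes $x_0,x_1,\ldots$. By (b), $P_{i+1}$ contains $K\cap V_{x_{i+2}}$, so
\[
P_i\setminus P_{i+1}\subseteq V_{x_i}\setminus V_{x_{i+2}}.
\]
The nodes $x_i$ lie on a spine along which $K$ is one strand. By Lemma~\ref{lem:words}(4), we can declare boundedly many pieces of the path \emph{exceptional}, including the last two, so that $X$ is constant on $P_i\setminus P_{j+1}$ whenever none of $P_i,\ldots,P_j$ is exceptional.

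In particular, a piece that is not exceptional has only one split child. Hence the subtree of split pieces has boundedly many leaves, and boundedly many pieces are exceptional on some path. For each such piece $P$, remove the node to which $\Gamma_P$ is attached, and a bounded set witnessing the norm of $X$ in $\Gamma_P$. The latter set contains the nodes of all split children of $P$. The bags of each remaining component are contained in an unsplit piece, in the bags of a remaining component of such a $\Gamma_P$, or in a set $P_i\setminus P_{j+1}$ as above. So $X$ is constant on them, as required.

\subparagraph*{Several names.}
Suppose $|I|\ge2$. Call a node $x$, equal to or below $c$, \emph{splitting} if $K\cap V_x$ is a union of two bundles at $x$ that have rank at most $k^*$ and fewer names. For such $x$, the set $K\cap V_x$ is resolved by induction. By substitution, we may treat the topmost splitting nodes as additional exits. Let $S'$ consist of the nodes from $c$ down that are not splitting and not below a splitting node. From now on, positions and locality refer to $S'$.

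Let $S''$ consist of the nodes of $S'$ at which a descending path of length $2L+4$ in $S'$ starts. If there are none, then $K$ is local. Otherwise, for each leaf $i$ of $S''$, let $\pi_i$ be a spine that goes to $i$ and then follows such a path. Let $t_i$ be its node at distance $L+2$ below $i$, and put $K_i=K\cap V_{t_i}$. The sets $K_i$ are nonempty, disjoint and local. We will use the following observation.
\begin{quote}
$(**)$ Let $x\in S'$ be high. If $x^\uparrow$ is not on $\pi_i$, and $V_{x^\uparrow}$ lies in the interior of $\pi_i$, then $K\cap V_x$ is contained in one strand of $\pi_i$.
\end{quote}
Indeed, let $Z$ be a strand of $\pi_i$ with a name in $I$. On $T_{x^\uparrow}$, both $Z$ and $K\setminus Z$ are traces of unions of classes of $\pi_i$, so they are repeatable. By Lemma~\ref{lem:subbundle}, they give bundles at $x$ with complementary sets of names. Since $x$ is not splitting, one of these has no names and is empty. In particular, $(**)$ shows that $K_j$ lies in one strand of $\pi_i$ for all $j\ne i$.

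Let $i\neq j$, and suppose that the strand of $\pi_i$ with name $\tau\in I$ is disjoint from $K_j$. We claim that $K_i$, and all elements of this strand in $V_c\setminus V_{t_i}$, belong to the strand of $\pi_j$ with name $\tau$. Form a fork from $\pi_i$ and $\pi_j$, whose final arcs start one step below $t_i$ and $t_j$. Our strand is disjoint from $V_{t_j}$. By Lemma~\ref{lem:fork}, above these final arcs it meets no strand of $\pi_j$ with another name. Its elements in $V_c$ belong to $K$, so they do belong to strands of $\pi_j$. This proves the claim for $V_c\setminus V_{t_i}$, and also for the elements of our strand in the first arc below $t_i$. The latter are in $K_i$, so $(**)$ gives the claim for all of $K_i$.

Fix a name $\sigma\in I$. Let $Z_i$ be the intersection of $V_c\setminus V_{t_i}$ with the strand of $\pi_i$ named $\sigma$. If $Z_i$ is disjoint from $K_j$, then the claim gives $Z_i\cup K_i\subseteq Z_j$. Otherwise $K_j\subseteq Z_i$. Applying the claim to a name $\tau\ne\sigma$ then shows that $Z_j$ is disjoint from $K_i$, and hence $Z_j\cup K_j\subseteq Z_i$. We can therefore number the leaves of $S''$ so that
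\[
\emptyset\subseteq Z_1\subseteq Z_1\cup K_1\subseteq Z_2\subseteq Z_2\cup K_2\subseteq\cdots\subseteq K.
\]
All these sets have bounded rank. By Lemma~\ref{lem:chain}, it remains to resolve the differences. The sets $K_i$ are local, so consider a gap $Z_{i+1}\setminus(Z_i\cup K_i)$. The first and last gaps are treated in the same way, with one spine instead of two.

Let $u\in K$, and let $x$ be the lowest node of $S''$ with $u\in V_x$. It is at bounded distance from the position of $u$. Suppose that $x$ is more than $L+2$ steps away from both $\pi_i$ and $\pi_{i+1}$. Choose a leaf $j$ of $S''$ equal to or below $x$; then $j\notin\{i,i+1\}$. By $(**)$, each of $Z_i$ and $Z_{i+1}$ contains $u$ exactly when it contains $K_j$. The set $K_j$ lies in both or in neither, so $u$ is not in the gap.

Thus all elements of the gap have positions at bounded distance from $\pi_i\cup\pi_{i+1}$. Cut the gap by the sets $V_t$ for $t$ on $\pi_i$. All resulting differences are local, except possibly the one in which $\pi_{i+1}$ branches off. Cut that one by the sets $V_t$ for $t$ on $\pi_{i+1}$, which leaves only local differences. Two applications of Lemma~\ref{lem:chain} resolve the gap.

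This completes the proof of Lemma~\ref{lem:bundle}, and with it the proofs of Lemma~\ref{lem:fragment} and Proposition~\ref{prop:tight}. \qed

\end{document}
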